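\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\kk}{\mathfrak k}
\newcommand{\p}{\mathfrak p}
\newcommand{\s}{\mathfrak s}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Hc}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\AV}{\operatorname{AV}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[Finite multiplicity and automatic continuity]{Finite multiplicity and automatic continuity in branching laws of real reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

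\begin{abstract}
Let $G\supset H$ be real reductive linear groups with compatible Cartan involutions, and let $V$ and $W$ be Harish-Chandra modules of $G$ and $H$. We prove that all $(\h,K_H)$-homomorphisms $V\to W$ extend continuously to the Casselman--Wallach globalizations if and only if they form a finite dimensional space. The pair $(G,H)$ need not be symmetric or spherical. More generally, every homomorphism which is finite under $U(\g_\C)^H$ is continuous. It follows that the algebraic and smooth branching laws of representations of minimal Gelfand--Kirillov dimension agree for all symmetric pairs, and that an algebraic big theta lift of finite length is the Harish-Chandra module of the smooth one. The proof joins a Harish-Chandra module to its globalization by a family of Hilbert norms which follows the Kostant--Sekiguchi correspondence.
\end{abstract}
\maketitle

\section{Introduction}

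We study the passage from algebra to analysis in branching problems for real reductive groups.

By a reductive group we mean a subgroup $G$ of $GL(N,\R)$ which is stable under transposition and has finite index in the real points of its Zariski closure. A \emph{reductive pair} $G\supset H$ consists of two such subgroups. We put $K=G\cap O(N)$ and $K_H=H\cap K$.

The branching problem for such a pair can be posed in two categories. Given Harish-Chandra modules $V$ of $G$ and $W$ of $H$, one may look for $(\h,K_H)$-homomorphisms $V\to W$. These are computed from $K$-types and recurrence relations. Or one may look for \emph{symmetry breaking operators}, that is, continuous $H$-homomorphisms between the Casselman--Wallach globalizations. These are the operators that occur in Plancherel formulas and in periods of automorphic forms. Restriction to $K$-finite vectors gives an injection
\begin{equation}\label{eqn:res}
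\Hom_H(V^\infty,W^\infty)\hookrightarrow\Hom_{\h,K_H}(V,W),
\end{equation}
and one speaks of \emph{automatic continuity} when it is onto.

Automatic continuity has usually been tied to the geometry of the subgroup. It holds for symmetric pairs when $W$ is trivial \cite{BaD,BrD}. It has been expected for all $W$ when $(G\times H)/\operatorname{diag}H$ is real spherical \cite{AGKL,Ko1}, which is the condition for all multiplicities to be finite \cite{KO}. Small representations suggest that this framework is too narrow. Kobayashi, \O rsted and Pevzner \cite{KOP} decomposed the most degenerate principal series $\pi_{i\lambda,\delta}$ of $GL(N,\R)$ with respect to all symmetric pairs and found bounded multiplicities, although most of these pairs violate the sphericity condition.

Our guiding principle is that \emph{the regularity of an intertwining operator is governed by the size of its multiplicity space, whatever the size of the subgroup}. It holds in the following sharp form.

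\begin{thm}\label{thm:main}
Let $G\supset H$ be any reductive pair, and let $V$ and $W$ be Harish-Chandra modules of $G$ and $H$.
\begin{enumerate}
\item[1)] Let $T\in\Hom_{\h,K_H}(V,W)$. If $T\circ U(\g_\C)^H$ is finite dimensional, then $T$ extends to a continuous $H$-homomorphism $V^\infty\to W^\infty$.
\item[2)] The map \eqref{eqn:res} is bijective if and only if $\Hom_{\h,K_H}(V,W)$ is finite dimensional.
\end{enumerate}
\end{thm}

The hypothesis concerns only the given $V$ and $W$. Other representations of $H$ may occur in $V$ with infinite multiplicity. We draw three consequences, stated precisely in Theorems \ref{thm:small}, \ref{thm:theta} and \ref{thm:formal}.
\begin{enumerate}
\item[1)] (\emph{Small representations}.) If $V$ is attached to the minimal nilpotent orbit, then \eqref{eqn:res} is bijective for every symmetric pair and every $W$. This covers all the restrictions $\pi_{i\lambda,\delta}|_H$ considered in \cite{KOP}.
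\item[2)] (\emph{Theta lifts}.) For any two commuting reductive subgroups, an algebraic big theta lift of finite length is the Harish-Chandra module of the smooth big theta lift. This applies to the exceptional dual pairs of Loke and Savin \cite{LS}.
\item[3)] (\emph{Eigenfunctions}.) On any reductive homogeneous space $G/H$, a formal power series at the origin which is finite under $K$ and under the invariant differential operators converges, extends to the whole space, and has moderate growth.
\end{enumerate}

Where does the continuity come from? A Harish-Chandra module lives microlocally on the nilpotent cone of $\p_\C$, and its globalization on that of $i\g$. Nahm's equations give a flow $\varphi_t$ which carries the first cone to the second in time $\pi/2$ (Section \ref{sec:nahm}), and which can be approximated by Hamiltonian flows of sums of Hermitian squares (Section \ref{sec:poly}). An invariant functional that is finite under $U(\g_\C)^H$ has its characteristic set in the null cone of $H$. The key observation is that \emph{the moving cone misses this null cone for $0<t<\pi/2$} (Section \ref{sec:null}). We quantize the flow by sums over words in $U(\g_\C)$ and prove a G\aa rding inequality for the resulting norms (Section \ref{sec:gar}). The regularity of the functional then improves in stages: from formal to convergent (Section \ref{sec:rad}), to a hyperfunction vector (Section \ref{sec:hilb}), and to a distribution vector (Section \ref{sec:dist}).

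We do not treat higher homology or non-linear covering groups. When the right-hand side of \eqref{eqn:res} is infinite dimensional, we do not decide whether the left-hand side is so too.

\medskip
\textbf{Notation:} $\g=\kk+\p$ is the Cartan decomposition and $\theta$ the Cartan involution. $G_\C$ is the identity component of the Zariski closure of $G$, and $G_u=G_\C\cap U(N)$. On $\g_\C$ we put $(\xi,\xi')=\operatorname{tr}\xi\xi'$ and $\langle\xi,\xi'\rangle=(\xi,\xi'^*)$. The sign $\perp$ refers to the bilinear form. The space of Hermitian elements is $\s=i\kk+\p$. The nilpotent cone of $\g_\C$ is $\Nc$, and $\Nc_\p=\Nc\cap\p_\C$. The associated variety $\AV(V)$ lies in $\Nc_\p$.

We regard $S(\g_\C)$ as the ring of holomorphic polynomials on $\g_\C$ by $X(\xi)=(\xi,X)$, with Poisson bracket $\{X,Y\}=[X,Y]$. We write $\hat f$ for the symmetrization of $f$, and $U_k$ for the standard filtration of $U(\g_\C)$. The full dual of $V$ is $V^*$, and its $K$-finite part is $V^\vee$.

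\section{Nahm's equations and a flow on the nilpotent cone}\label{sec:nahm}

On a single orbit, the structure described in this section is due to Kronheimer \cite{Kr} and Vergne \cite{Ve}, and the function $\rho$ below is the hyperk\"ahler potential (see also \cite{Bry}). We need uniform control across orbits. We therefore give proofs, using the variational approach of Donaldson \cite{Do}.

For $\xi\in\g_\C$ and $0<T\le\infty$ we set
\begin{equation}\label{eqn:action}
\rho_T(\xi):=\inf_g\int_0^T\Bigl(\frac12|\alpha|^2+\frac14|\beta|^2\Bigr)d\tau,\qquad\rho:=\rho_\infty .
\end{equation}
Here $g$ runs over locally $H^1$ paths in $G_\C$ with $g(0)=1$, $\beta=\Ad(g)\xi$, and $\alpha$ is the Hermitian part of $-g'g^{-1}$.

The integrand depends only on the path $\gamma=G_ug$ in the non-positively curved symmetric space $\mathcal Y=G_u\backslash G_\C$. It equals $\frac12|\gamma'|^2+P(\gamma)$, where $P(G_ug)=\frac14|\Ad(g)\xi|^2$. The function $P$ is convex, being a positive sum of exponentials along each geodesic $G_ue^{sY}g$ ($Y\in\s$). We may lift $\gamma$ so that $g'=-\alpha g$. The infimum over paths starting at $G_ug_0$ is $\rho(\Ad(g_0)\xi)$.

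\begin{prop}\label{prop:nahm}
\begin{enumerate}
\item[1)] The function $\rho$ is continuous and $G_u$-invariant on $\Nc$. It satisfies $\rho(z\xi)=|z|\rho(\xi)$ for $z\in\C$, and $c|\xi|\le\rho(\xi)\le C|\xi|$ with $c,C>0$.
\item[2)] There is a continuous map $m:\Nc\to\s$ such that, for $Y\in\s$, the function $s\mapsto\rho(\Ad(e^{sY})\xi)$ is convex with derivative $(m(\xi),Y)$ at $s=0$. We have $m(\Nc_\p)\subset i\kk$.
\item[3)] For $\xi\in\Nc$ write $T_1=m(\xi)$ and $\xi=T_2+iT_3$ with $T_2,T_3\in\s$. Then
\[
\varphi_t(\xi):=-T_1\sin t+T_2\cos t+iT_3
\]
lies in $\Nc$, and $m(\varphi_t(\xi))=T_1\cos t+T_2\sin t$. The curve $\varphi_t(\xi)$ is the only solution in $\Nc$ of $\dot\xi=-m(\xi)$ with initial value $\xi$.
\end{enumerate}
\end{prop}

\begin{proof}
Invariance is clear, and homogeneity follows by rescaling $\tau$. Let $|\xi|=1$. During $0\le\tau\le1$ a path either leaves the unit ball of $\mathcal Y$ or stays where $P$ is bounded below. This gives the lower bound. For the upper bound, conjugate $\xi$ by $G_u$ into the nilradical of a fixed Borel subalgebra. Take $Y\in\s$ with eigenvalues at least $1$ on this nilradical, and use $g=(1+\tau)^{-Y}$.

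\emph{Minimizers.} For $\xi\in\Nc$ a minimizer exists, by weak compactness on bounded intervals and Fatou's lemma. Replacing $g$ by $e^{Y(\tau)}g$, with $Y(\tau)\in\s$ of compact support, changes the action to first order by
\begin{equation}\label{eqn:var}
(\alpha(0),Y(0))+\int_0^\infty\bigl(\alpha'+\tfrac12[\beta,\beta^*],Y\bigr)d\tau .
\end{equation}
Hence a minimizer satisfies
\begin{equation}\label{eqn:nahm}
\alpha'=-\tfrac12[\beta,\beta^*],\qquad\beta'=-[\alpha,\beta],
\end{equation}
that is, $\nabla_\tau\gamma'=\operatorname{grad}P$. The quantity $|\alpha|^2-\frac12|\beta|^2$ is constant and integrable, so it vanishes. Tails of minimizers are minimizers. Therefore $\frac d{d\tau}\rho(\beta)=-\frac12|\beta|^2\le-c'\rho(\beta)^2$, and
\begin{equation}\label{eqn:decay}
|\alpha(\tau)|+|\beta(\tau)|\le C'\min(|\xi|,\tau^{-1}).
\end{equation}

Consider two solutions of \eqref{eqn:nahm} with $\beta(0)=\xi$ and $\alpha\to0$. The distance between the corresponding paths in $\mathcal Y$ is convex in $\tau$, because $P$ and the distance function on $\mathcal Y\times\mathcal Y$ are convex. It vanishes at $0$ and is $o(\tau)$, so it is zero. Thus \emph{the minimizer is the only such solution}. We put $m(\xi):=\alpha(0)$.

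If $\xi_k\to\xi$, every limit of the corresponding solutions satisfies \eqref{eqn:decay}, and so is the minimizer for $\xi$. Hence $m$ is continuous, and so is $\rho$ by dominated convergence. Uniqueness also gives $m(-\theta\xi)=\theta m(\xi)$, whence $m(\Nc_\p)\subset i\kk$.

\emph{Derivatives.} The function $r(G_ug)=\rho(\Ad(g)\xi)$ is convex on $\mathcal Y$, since the action is convex under geodesic interpolation of paths. The variation $Y(\tau)=\max(1-\tau,0)Y$ in \eqref{eqn:var} gives
\[
\rho(\Ad(e^Y)\xi)\le\rho(\xi)+(m(\xi),Y)+C''|Y|^2\qquad(|Y|\le1),
\]
locally uniformly in $\xi$. So $r$ is both convex and locally semiconcave, and hence of class $C^{1,1}$. This proves 2), and shows that $m$ is locally Lipschitz on each $G_\C$-orbit.

\emph{Rotation.} With $\alpha=T_1$ and $\beta=T_2+iT_3$, the system \eqref{eqn:nahm} reads $T_1'=i[T_2,T_3]$ and its cyclic permutations. These are Nahm's equations, and they are invariant under $SO(3)$. A rotated solution still tends to $0$. Its $\beta(0)$ is therefore nilpotent, and it is a minimizer. This proves the formula for $m(\varphi_t(\xi))$ and the differential equation.

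We next show that $\varphi_t$ preserves $G_\C$-orbits. In the variable $x=\log\tau$, the pair $(a,b)=(\tau\alpha,\tau\beta)$ is a bounded solution of
\[
\frac{da}{dx}=a-\tfrac12[b,b^*],\qquad\frac{db}{dx}=b-[a,b].
\]
This is the gradient flow of $\frac12(|a|^2+|b|^2-\langle[a,b],b\rangle)$. Its limit set as $x\to\infty$ is compact and connected, and consists of critical points. At such a point $(2a,b,b^*)$ is an $\mathfrak{sl}_2$-triple or zero. The eigenvalues of $\ad a$, and hence the dimension of the orbit of $b$, are constant on the limit set. So all limits of $b$ lie in one orbit $\mathcal O$.

For large $x$ let $b_0$ be the point of $\mathcal O$ nearest to $b$, and put $n=b-b_0$. Then $[b_0^*,n]=0$. Since $b_0-[a,b_0]$ is tangent to $\mathcal O$,
\[
\frac12\frac d{dx}|n|^2=|n|^2-\langle[a,n],n\rangle .
\]
At a critical point, $\ad a$ is non-positive on the kernel of $\ad b^*$. By compactness, the right-hand side is non-negative for large $x$. As $n\to0$, we get $n=0$ for large $x$, and so $\xi\in\mathcal O$. Rotating a non-zero critical point replaces $b$ by a non-zero nilpotent element of the same $\mathfrak{sl}_2$. Hence $\varphi_t(\xi)\in\mathcal O$ as well.

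Finally, let $\xi(t)$ be any solution in $\Nc$. The set of times at which its orbit has the largest dimension is open. On a component of this set, $\xi(t)$ stays in one orbit, where $m$ is locally Lipschitz. So it is a trajectory of $\varphi$ there. By continuity it lies in the same orbit at the end points of the component. The component is therefore the whole interval of definition.
\end{proof}

\begin{lem}\label{lem:pc}
The set $\{\xi\in\Nc:\rho(\xi)\le1\}$ is polynomially convex.
\end{lem}

\begin{proof}
A path of action $A$ on $[0,T]$ has a point with $|\beta|^2\le4A/T$. Since $\rho\le C|\cdot|$, it follows that $\rho_T$ increases to $\rho$ on $\Nc$. The cone $\Nc$ is algebraic, and polynomial hulls equal plurisubharmonic hulls \cite[Theorem 4.3.4]{Ho}. So it suffices to show that $\rho_T$ is plurisubharmonic on $\g_\C$ for $T<\infty$.

The function $\rho_T$ is an infimum of continuous functions indexed by smooth controls $\alpha$, so it is upper semicontinuous. Let $\xi(z)=\xi_0+z\xi_1$ and $\eps>0$. Choose nearly optimal controls on finitely many arcs of the unit circle, and interpolate linearly on very short arcs between them. This gives a smooth family of paths $g(z,\tau)$, $|z|=1$, whose mean action is at most $\eps$ plus the mean of $\rho_T(\xi(z))$.

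The Iwasawa decomposition of the loop group \cite[Theorem 8.1.1 and \S8.6]{PrS} gives a smooth factorization $g=ug_+$. Here $u$ takes values in $G_u$, $g_+$ extends to a holomorphic map of the disc into $G_\C$, and $g_+(z,0)=1$. On the circle, $g_+$ and $g$ have the same action. In the disc the action of $g_+$ is subharmonic, since $\beta$ is holomorphic and $\alpha$ is harmonic in $z$. Its value at $z=0$ is at least $\rho_T(\xi_0)$. This proves the sub-mean inequality.
\end{proof}

\section{Polynomial approximation of the flow}\label{sec:poly}

An \emph{alphabet} is a finite linearly independent family $b=(b_i)$ of homogeneous elements of $S(\g_\C)$, of degrees $d_i\ge1$, with two properties. The members of degree one form a basis of $\g_\C$. The group $G_u$ transforms the members of each degree by unitary matrices.

For $\xi\ne0$ define $\rho_b(\xi)>0$ by $\sum_i|b_i(\xi)|^2\rho_b(\xi)^{-2d_i}=1$. The set
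\[
Z_b:=\{\rho_b=1\}=\Bigl\{\sum\nolimits_i|b_i|^2=1\Bigr\}
\]
is a compact smooth hypersurface. On it we put
\[
D:=\sum_id_i|b_i|^2,\qquad m_b(\xi):=\frac1{D(\xi)}\sum_i\overline{b_i(\xi)}\,[\xi,\nabla b_i(\xi)],
\]
where the gradient is taken for the bilinear form. Implicit differentiation gives
\[
\frac d{ds}\Big|_{s=0}\rho_b(\Ad(e^{sX})\xi)=\Re(m_b(\xi),X)\qquad(X\in\g_\C).
\]
Since $\rho_b$ is $G_u$-invariant, $m_b$ takes values in $\s$. The derivative of $f\in S(\g_\C)$ along the real vector field $-m_b$ is
\begin{equation}\label{eqn:field}
\mathcal Xf=\frac1D\sum_i\{f,b_i\}\,\overline{b_i}.
\end{equation}
By antisymmetry of the bracket, $\mathcal X$ is tangent to $Z_b$. Let $\psi^b_t$ be its flow on $Z_b$. It preserves $G_\C$-orbits, by the form of $m_b$.

\begin{prop}\label{prop:approx}
There is a sequence of alphabets $b^k$ such that $\rho_{b^k}/\rho\to1$ uniformly on $\Nc\setminus\{0\}$. If $\xi_k\in\Nc\cap Z_{b^k}$ and $\xi_k\to\xi$, then $m_{b^k}(\xi_k)\to m(\xi)$, and $\psi_t^{b^k}(\xi_k)\to\varphi_t(\xi)$ uniformly for $0\le t\le\pi/2$.
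\end{prop}

\begin{proof}
Let $\mathcal K$ be the set in Lemma \ref{lem:pc}, and let $\xi_0\in\Nc\setminus\mathcal K$. Some homogeneous $f$ satisfies $|f(\xi_0)|>\max_{\mathcal K}|f|$. Otherwise Cauchy's inequalities would give $|p(r\xi_0)|\le(1-r)^{-1}\max_{\mathcal K}|p|$ for all polynomials $p$ and $0<r<1$. Taking powers of $p$, we would get $r\xi_0\in\mathcal K$ for all such $r$.

Given $\eps>0$, compactness now yields finitely many homogeneous $f_a$, of a common degree $d$, such that $(1+\eps)^{-1}\rho\le\max_a|f_a|^{1/d}\le\rho$ on $\Nc$. For large $l$, the $2dl$-th root of
\[
q(\xi)=\int_{G_u}\sum_a|f_a(\Ad(u)\xi)|^{2l}\,du
\]
lies between $(1+\eps)^{-1}\rho$ and $(1+\eps)\rho$ on $\Nc$. Write $q=\sum|b_i|^2$ with linearly independent $b_i$ of degree $dl\ge2$. As $q$ is invariant, $G_u$ transforms them unitarily. Adjoin a sufficiently small multiple of an orthonormal basis of $\g_\C$. Letting $\eps\to0$ gives the required sequence.

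For $Y\in\s$, the function $\sum_i|b_i(\Ad(e^{sY})\xi)|^2e^{-2d_iy}$ is a positive sum of exponentials in $(s,y)$. So its sublevel sets are convex. Hence $\log\rho_b(\Ad(e^{sY})\xi)$ is convex in $s$, and so is its exponential. When convex functions converge to a differentiable one, their derivatives converge. This gives $m_{b^k}(\xi_k)\to m(\xi)$.

The curves $\psi_t^{b^k}(\xi_k)$ are therefore equicontinuous, and every limit curve solves $\dot\xi=-m(\xi)$ in $\Nc$. Proposition \ref{prop:nahm} 3) identifies the limit.
\end{proof}

\section{The flow and the null cone of $H$}\label{sec:null}

Fix homogeneous generators $f_1,\dots,f_r$ of $S(\g_\C)^H$, of positive degrees $k_j$, and put
\[
\Sigma:=\{\xi\in\g_\C:\ \xi\perp\h,\ f_1(\xi)=\dots=f_r(\xi)=0\}.
\]
The invariants $f_j$ cut out the null cone of the complex reductive group $H_\C$. By its Cartan decomposition,
\[
\inf\{|\Ad(e^Y)\xi|:Y\in\s\cap\h_\C\}=0\qquad(\xi\in\Sigma).
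\]
In particular $\Sigma\subset\Nc$. The next lemma is the convexity argument of Kempf and Ness \cite{KN}.

\begin{lem}\label{lem:KN}
If $0\ne\xi\in\Sigma$, then neither $[\xi,\xi^*]$ nor $m(\xi)$ is orthogonal to $\h$.
\end{lem}

\begin{proof}
For $Y\in\s\cap\h_\C$, the functions $\frac12|\Ad(e^{sY})\xi|^2$ and $\rho(\Ad(e^{sY})\xi)$ are convex. Their derivatives at $0$ are $([\xi,\xi^*],Y)$ and $(m(\xi),Y)$. If one of these vanished for all $Y$, the infimum above would be positive.
\end{proof}

For an alphabet $b$ we set $\Gamma_t:=\psi^b_t(\Nc_\p\cap Z_b)$.

\begin{prop}\label{prop:avoid}
There is a constant $C_0>0$, depending only on $\g$, with the following property. For every $0<\eps<\pi/4$ there is an alphabet such that, for all $0<t\le\pi/2-\eps$,
\begin{enumerate}
\item[1)] $\Gamma_t\cap\Sigma=\emptyset$;
\item[2)] $\Gamma_t\cap i\g=\emptyset$;
\item[3)] $|\Re(\xi,X)|<C_0(\pi/2-t)$ for all $\xi\in\Gamma_t$ and all unit vectors $X\in\p$.
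\end{enumerate}
\end{prop}

\begin{proof}
We show that $b^k$ works for large $k$. Let $\xi\in\Nc_\p$ with $\rho(\xi)=1$. Then $T_1\in i\kk$ and $T_2,T_3\in\p$. Also $|T_2|=|T_3|\ne0$, because $(\xi,\xi)=0$. For $X\in\g$ we have $\Re(\varphi_t(\xi),X)=(T_2,X)\cos t$. So 2) and 3) follow from Proposition \ref{prop:approx}, with $C_0=1+\max\{|\xi|:\xi\in\Nc,\ \rho(\xi)\le1\}$.

Suppose that 1) fails for infinitely many $k$. Then there are $\xi_k\in\Nc_\p\cap Z_{b^k}$ and $0<t_k\le\pi/2-\eps$ with $\psi^{b^k}_{t_k}(\xi_k)\in\Sigma$. We may assume $\xi_k\to\xi$ and $t_k\to t$, so that $0\ne\varphi_t(\xi)\in\Sigma$.

Assume $t>0$. Pairing $\varphi_t(\xi)$ with $\kk\cap\h$ gives $T_1\perp\h$. Pairing it with $\p\cap\h$ and taking real parts gives $T_2\perp\h$. Hence $m(\varphi_t(\xi))=T_1\cos t+T_2\sin t$ is orthogonal to $\h$. This contradicts Lemma \ref{lem:KN}.

Assume $t=0$. Then $\xi\in\Sigma$, and for $Y\in\kk\cap\h$ we have
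\[
0=t_k^{-1}\bigl(\psi^{b^k}_{t_k}(\xi_k)-\xi_k,Y\bigr)\longrightarrow-(m(\xi),Y).
\]
As $m(\xi)\in i\kk$, we get $m(\xi)\perp\h$, again a contradiction.
\end{proof}

\section{G\aa rding inequality for words in $U(\g_\C)$}\label{sec:gar}

In Sections \ref{sec:gar}--\ref{sec:dist} we assume that $G$ is the group of real points of $G_\C$, so that $K\subset G_u$.

We begin with a moment problem. It is a case of the representation theorem for archimedean semirings (\emph{cf}. \cite{PuS}).

\begin{lem}\label{lem:moment}
Let $b$ be an alphabet, and let $\ell$ be a linear functional on the polynomials in $(s,\xi,\bar\xi)$. Assume that $\ell$ vanishes on the ideal generated by $1-\sum|b_i|^2$, and that $\ell(s^p(1-s)^q|f|^2)\ge0$ for all integers $p,q\ge0$ and all $f\in S(\g_\C)$. Then $\ell$ is given by a positive measure on $[0,1]\times Z_b$. The same holds without the variable $s$.
\end{lem}

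\begin{proof}
Work with real polynomials modulo the ideal. The cone $\mathcal C$ generated by the $s^p(1-s)^q|f|^2$ is closed under products and spans this algebra.

For each $F\in\mathcal C$ there is a constant $c$ with $c-F\in\mathcal C$. This is clear for $s$, $1-s$ and the $|b_i|^2$. It passes to products by $cc'-FF'=c'(c-F)+F(c'-F')$. It then passes to all $|f|^2$ by the parallelogram law, since the $b_i$ contain a basis of $\g_\C$.

So the functionals that are non-negative on $\mathcal C$ form a cone with compact base $\{\ell(1)=1\}$. If $\ell$ is extreme and $F,1-F\in\mathcal C$, then $\ell=\ell(F\,\cdot)+\ell((1-F)\,\cdot)$ forces $\ell(F\,\cdot)=\ell(F)\ell$. Thus extreme points are multiplicative, and so are evaluations at points of $[0,1]\times Z_b$. Apply the Krein--Milman theorem.
\end{proof}

Fix an alphabet $b$. For a word $I=(i_1,\dots,i_l)$ put $|I|=d_{i_1}+\dots+d_{i_l}$ and $\hat b_I=\hat b_{i_1}\cdots\hat b_{i_l}$. Let $V_0\subset V$ be a finite dimensional $K$-stable generating subspace. Let $(v_j)$ be an orthonormal basis of $V_0$ for a $K$-invariant inner product.

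For a linear map $\eta$ from $V$ to a Hilbert space and $u\in U(\g_\C)$, write $\eta[u]=(\eta(uv_j))_j$. We define
\[
a_n(\eta):=\sum_{|I|=n}\|\eta[\hat b_I]\|^2,\qquad\|\eta\|_t^2:=\sum_{n\ge0}\frac{t^{2n}}{n!^2}\,a_n(\eta).
\]
We call the radius of convergence of this series the \emph{radius} of $\eta$. For letters of degree one, such sums go back to the theory of analytic vectors \cite{Ne,Go}.

More generally, for a positive sequence $w$ put $\|\eta\|_w^2=\sum w(n)^2a_n(\eta)$. Fix a constant $A\ge1$. We say that $w$ is \emph{$(t,\eps)$-adapted} if the ratios $r_n=(n+1)w(n+1)/w(n)$ satisfy
\[
r_n\ge A^{-1},\qquad|r_n-t|\le\eps+\frac A{n+1}.
\]
For $f\in S(\g_\C)$ with homogeneous parts $f^{(k)}$, and for two words $I,J$, we set
\[
\Phi_{I,J}(f):=\sum_kw(|I|+|J|+k)\,\eta[\hat b_I\,\hat f^{(k)}\,\hat b_J].
\]
A linear functional $L=L_{w,\eta}$ on the polynomials in $(\xi,\bar\xi)$ is defined by
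\[
L(f\bar g):=\sum_J\langle\Phi_{\emptyset,J}(f),\Phi_{\emptyset,J}(g)\rangle\qquad(f,g\in S(\g_\C)).
\]

\begin{thm}[G\aa rding inequality]\label{thm:gar}
Let $t>0$, and let $F$ be a real polynomial in $(\xi,\bar\xi)$ which is positive on $\Gamma_t$. Then there are $\eps,C,n_0>0$ such that
\[
L_{w,\eta}(F)\ge\eps\|\eta\|_w^2-C\sum_{n\le n_0}w(n)^2a_n(\eta)
\]
for all $(t,\eps)$-adapted $w$ and all $\eta$ with $\|\eta\|_w<\infty$.
\end{thm}

\begin{proof}
The functional $L$ inserts $f$ at the left end of a word. We compare it with insertion at the right end and in the middle. With $n=|I|+|J|$ and $\chi$ a polynomial in $s$, put
\begin{align*}
L^0(f\bar g)&=\sum_I\langle\Phi_{I,\emptyset}(f),\Phi_{I,\emptyset}(g)\rangle,\\
L^{\mathrm{mid}}(\chi f\bar g)&=\sum_{I,J}\frac1{n+1}\,\chi\Bigl(\frac{|J|}{n+1}\Bigr)\langle\Phi_{I,J}(f),\Phi_{I,J}(g)\rangle .
\end{align*}

\emph{Step 1: bounds.} An element $u\in U_k$ is a linear combination of $\hat b_{I'}$ with $|I'|\le k$. For fixed $I'$ and $n$, a word has at most $n+1$ decompositions $II'J$ with $|I|+|J|=n$. Hence
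\begin{equation}\label{eqn:bound}
\frac{w(n+k)^2}{n+1}\sum_{|I|+|J|=n}\|\eta[\hat b_Iu\hat b_J]\|^2\le C_u\sum_{j=0}^kw(n+j)^2a_{n+j}(\eta).
\end{equation}
The sums with $I=\emptyset$, or with $J=\emptyset$, satisfy the same bound without the denominator $n+1$. So on a fixed polynomial, all three functionals are $O(\|\eta\|_w^2)$.

Suppose that the theorem fails. For each integer $l\ge1$ there are then a $(t,1/l)$-adapted $w$ and an $\eta$ with $\|\eta\|_w=1$ and
\[
L(F)<\frac1l-l\sum_{n\le l}w(n)^2a_n(\eta).
\]
As $l\to\infty$, the last sum tends to $0$, and $\limsup L(F)\le0$. We pass to a subsequence along which the three functionals converge.

By \eqref{eqn:bound}, any of these sums tends to zero if its terms are multiplied by factors of size $O(l^{-1}+(n+1)^{-1})$. We call such errors negligible. For instance, $w(n+k)/w(n+k-1)=O((n+1)^{-1})$, so changing $\hat f^{(k)}$ by an element of $U_{k-1}$ is negligible. In particular, up to negligible errors,
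\begin{equation}\label{eqn:shift}
\Phi_{I,J}(b_if)=\Phi_{I,iJ}(f)=\Phi_{Ii,J}(f).
\end{equation}

\emph{Step 2: limit measures.} Every non-empty word is uniquely of the form $iJ$, and uniquely of the form $Ii$. So \eqref{eqn:shift} shows that each limit functional takes the same value on $\sum_i|b_i|^2f\bar g$ as on $f\bar g$, also with a factor $\chi$. Indeed, the missing terms with an empty word tend to zero, and the shift of $n$ and $|J|$ by $d_i$ in $L^{\mathrm{mid}}$ is negligible.

By Lemma \ref{lem:moment}, the limits of $L$ and $L^0$ are probability measures $\nu_1$ and $\nu_0$ on $Z_b$. The limit of $L^{\mathrm{mid}}$ is a measure $\nu$ on $[0,1]\times Z_b$.

Let $f$ be homogeneous of degree $k$ and annihilate the graded module of the filtration $U_nV_0$. Then $\hat fV_0\subset U_{k-1}V_0$, so $L^0(|f|^2)$ is negligible. Hence $\nu_0$ is supported in $\AV(V)\subset\Nc_\p$.

\emph{Step 3: transport.} Let $f$ and $g$ be homogeneous, and $k=\deg f$. Fix a word of degree $n$. As the cut $(I,J)$ moves from its right end to its left end, the increments of
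\[
\chi\Bigl(\frac{|J|}{n+1}\Bigr)\langle\Phi_{I,J}(f),\Phi_{I,J}(g)\rangle
\]
telescope. Summed over all words, the total tends to $\chi(1)\int f\bar g\,d\nu_1-\chi(0)\int f\bar g\,d\nu_0$.

Now consider one step, from $(Ii,J)$ to $(I,iJ)$. The factor $\chi$ increases by
\[
\frac{d_i}{n+1}\,\chi'\Bigl(\frac{|J|}{n+1}\Bigr)+O((n+1)^{-2}).
\]
The vector $\Phi(f)$ increases by $w(n+k)\,\eta\bigl[\hat b_I[\hat f,\hat b_i]\hat b_J\bigr]$. The commutator lies in $U_{k+d_i-1}$ and has symbol $\{f,b_i\}$. Moreover
\[
\frac{w(n+k)}{w(n+k-1)}=\frac{t+O(l^{-1}+(n+1)^{-1})}{n+1}.
\]
So this increment may be replaced by $\frac t{n+1}\Phi_{I,J}(\{f,b_i\})$. The same applies to $g$. By \eqref{eqn:shift}, the sum of all increments therefore tends to
\[
\int\Bigl(\chi'Df\bar g+t\chi\sum_i\bigl(\{f,b_i\}\,\overline{b_ig}+b_if\,\overline{\{g,b_i\}}\bigr)\Bigr)d\nu .
\]
In view of \eqref{eqn:field}, we have proved that
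\[
\int\phi(1,\cdot)\,d\nu_1-\int\phi(0,\cdot)\,d\nu_0=\int(\partial_s\phi+t\mathcal X\phi)\,D\,d\nu
\]
for all polynomials $\phi$. By approximation this holds for all $\phi\in C^1([0,1]\times Z_b)$.

Take $\phi(s,\xi)=F(\psi^b_{t(1-s)}(\xi))$. The right-hand side vanishes, and we obtain
\[
\lim L(F)=\int F\,d\nu_1=\int F\circ\psi^b_t\,d\nu_0>0 .
\]
This contradicts Step 1.
\end{proof}

\section{Radius of an invariant functional}\label{sec:rad}

We consider linear maps $\eta:V\to\C^e$ satisfying
\begin{equation}\label{eqn:sys}
\eta\circ Y=0\quad(Y\in\h),\qquad\eta\circ\hat f_j=c_j\circ\eta\quad(1\le j\le r),
\end{equation}
where the $c_j$ are constant matrices. The cone $\Nc_\p$ may meet $\Sigma$, so the starting time $t=0$ needs a separate argument. It is modelled on the quantum de Finetti theorem \cite{HM}.

\begin{prop}\label{prop:pos}
A solution of \eqref{eqn:sys} has positive radius for every alphabet.
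\end{prop}

\begin{proof}
Each $\hat b_i$ is a linear combination of products of $d_i$ elements of $\g_\C$. So it suffices to treat the alphabet given by an orthonormal basis $(X_i)$ of $\g_\C$. Then $a_n(\eta)=\|S_n\|^2$, where $S_n$ is the tensor
\[
S_n(Y_1,\dots,Y_n)=\eta[Y_1\cdots Y_n].
\]
Put $e_n=\max_{j<n}\|S_j\|$. It is enough to prove $\|S_n\|\le Cne_n$ for large $n$. Suppose, on the contrary, that $S_n\ne0$ and $ne_n/\|S_n\|\to0$ along a sequence $n\to\infty$.

Exchanging two adjacent arguments changes $S_n$ by $O(\|S_{n-1}\|)$. Therefore
\begin{equation}\label{eqn:exch}
\text{moving boundedly many arguments changes $S_n$ by $o(\|S_n\|)$,}
\end{equation}
uniformly in their old and new positions.

For homogeneous $f,g$ of the same degree $k$, define along a subsequence
\[
\ell(f\bar g)=\lim\|S_n\|^{-2}\sum_{|I|=n-k}\langle\eta[X_I\hat f],\eta[X_I\hat g]\rangle .
\]
Put $\ell(f\bar g)=0$ if the degrees differ. Changing $\hat f$ by an element of $U_{k-1}$ does not affect the limit. Hence $\ell(\sum_i|X_i|^2f\bar g)=\ell(f\bar g)$. By Lemma \ref{lem:moment}, $\ell$ is a probability measure $\nu$ on the unit sphere. As in Step 2 above, it is supported in $\Nc_\p$. By \eqref{eqn:exch} we may move $\hat f$ and $\hat g$ to the left of $X_I$. Then \eqref{eqn:sys} shows that $\nu$ is also supported in $\Sigma$.

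Let $Y\in\kk\cap\h$, and let $A_p$ be the skew-Hermitian operator which applies $\ad Y$ to the $p$-th argument. Since $\eta\circ Y=0$ and $YV_0\subset V_0$, we have $\|\sum_pA_pS_n\|\le C\|S_n\|$. Squaring gives
\[
\sum_{p\ne q}\langle A_pA_qS_n,S_n\rangle=O(n\|S_n\|^2).
\]
By \eqref{eqn:exch}, the $n(n-1)$ terms agree up to $o(\|S_n\|^2)$. Hence $\langle A_{n-1}A_nS_n,S_n\rangle=o(\|S_n\|^2)$. This says that $\ell(\mu_Y^2)=0$, where
\[
\mu_Y(\xi)=\sum_i(\xi,[Y,X_i])\,\overline{(\xi,X_i)}=-([\xi,\xi^*],Y).
\]
The function $\mu_Y$ is purely imaginary, so it vanishes on the support of $\nu$. For $\xi\in\p_\C$ we have $[\xi,\xi^*]\in i\kk$. Thus $[\xi,\xi^*]\perp\h$ on the support of $\nu$, contrary to Lemma \ref{lem:KN}.
\end{proof}

\begin{prop}\label{prop:radius}
For an alphabet as in Proposition \ref{prop:avoid}, every solution of \eqref{eqn:sys} has radius greater than $\pi/2-\eps$.
\end{prop}

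\begin{proof}
Suppose that the radius $t$ lies in $(0,\pi/2-\eps]$. Let $Y$ run over a basis of $\h$. The polynomial $F=\sum_Y|Y|^2+\sum_j|f_j|^2$ is positive on $\Gamma_t$.

For $0<\eps'<t/2$ and an integer $q$, define $w_q$ by $w_q(0)=1$ and
\[
r_n=t+\eps'\quad(n<q),\qquad r_n=t-\eps'\quad(n\ge q).
\]
These sequences are $(t,\eps')$-adapted, with $A=\max(1,2/t)$. The norms $\|\eta\|_{w_q}$ are finite, and tend to infinity with $q$. By \eqref{eqn:sys},
\begin{equation}\label{eqn:small}
L_{w_q,\eta}(F)\le C\sum_n\Bigl(\eps'+\frac1{n+1}\Bigr)w_q(n)^2a_n(\eta),
\end{equation}
with $C$ independent of $q$ and $\eps'$. (The term $\eps'$ is included for later use.) For small $\eps'$, Theorem \ref{thm:gar} then bounds $\|\eta\|_{w_q}^2$ by a multiple of a fixed finite number of its terms. These terms are independent of $q$ for large $q$, a contradiction.
\end{proof}

\section{From words to a Hilbert globalization}\label{sec:hilb}

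Let $(Y_a)$ be an orthonormal basis of $\kk$, and put $\Lambda=(1-\sum Y_a^2)^{1/2}$. It acts by a scalar $\lambda_\gamma\ge1$ on the $\kk$-isotypic component of highest weight $\gamma$.

By Casselman's theorem \cite[\S4.2]{Wa}, $V^\vee$ embeds into the representation induced from a finite dimensional representation of a minimal parabolic subgroup. We give $V^\vee$ the $L^2(K)$-norm of the compact picture. Let $(\pi,\Hc)$ be the dual of its completion. This is a Hilbert globalization of $V$ on which $K$ acts unitarily.

We regard operators on $V^\vee$ as block matrices indexed by pairs $(\gamma',\gamma)$, and denote the adjoint by $\dagger$. An operator is \emph{banded} if its blocks vanish for large $|\gamma'-\gamma|$. Let $\Psi^k$ be the space of banded operators whose blocks have norm $O(\lambda_\gamma^k)$. Such operators satisfy $\|Ty\|\le C\|\Lambda^ky\|$. They also act on $V^*$, which is the product of the isotypic components of $V^\vee$. Clearly
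\[
\Psi^k\Psi^l\subset\Psi^{k+l},\qquad(\Psi^k)^\dagger=\Psi^k,\qquad[\Lambda^a,\Psi^k]\subset\Psi^{k+a-1}.
\]
In the compact picture, $X\in\g$ acts by a real vector field plus a smooth endomorphism. Hence
\begin{equation}\label{eqn:skew}
U_k\subset\Psi^k,\qquad X+X^\dagger\in\Psi^0\quad(X\in\g).
\end{equation}
By duality the same statements hold on $V$.

We shall use two known results.

\begin{fact}\label{fact:glob}
\begin{enumerate}
\item[1)] \emph{(Casselman--Wallach; see \cite{BK}.)} The space $V^\infty$ consists of the $v\in\Hc$ with $\|\Lambda^sv\|<\infty$ for all $s$, and these norms define its topology.
\item[2)] \emph{(Schmid \cite{Sc}; see \cite[Theorem 1.2]{GKKS} for a complete proof.)} If $v\in\Hc$ and $\|e^{\delta\Lambda}v\|<\infty$ for some $\delta>0$, then $v=\sum_j\pi(\phi_j)v_j$ with $\phi_j\in C_c^\infty(G)$.
\end{enumerate}
\end{fact}

\begin{lem}\label{lem:iota}
For an alphabet as in Proposition \ref{prop:avoid}, the inclusion $\iota:V\to\Hc$ has radius greater than $\pi/2-\eps$.
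\end{lem}

\begin{proof}
The radius $t$ is positive because $\g\subset\Psi^1$. Suppose $t\le\pi/2-\eps$. Let $X$ run over a basis of $\g$. The polynomial $F=\sum_X(X+\bar X)^2$ is positive on $\Gamma_t$, by Proposition \ref{prop:avoid} 2). Writing $y=\hat b_Jv_j$ and $n=|J|$, we have
\[
L_{w,\iota}(F)=2\sum_{X,J,j}\Bigl(w(n+1)^2\|Xy\|^2+w(n+2)w(n)\Re\langle X^2y,y\rangle\Bigr).
\]
By \eqref{eqn:skew}, $\langle X^2y,y\rangle=-\|Xy\|^2+O(\|Xy\|\,\|y\|)$. For the sequences $w=w_q$ of the previous proof,
\[
w(n+2)w(n)=w(n+1)^2\bigl(1+O(\eps'+(n+1)^{-1})\bigr).
\]
So \eqref{eqn:small} holds for $\iota$, and we reach the same contradiction.
\end{proof}

\begin{prop}\label{prop:compare}
For every $\delta>0$ there is $0<\eps<\pi/4$ such that, for any alphabet as in Proposition \ref{prop:avoid},
\[
\|e^{-\delta\Lambda}\eta\|\le C\|\eta\|_{\pi/2-\eps}\qquad(\eta\in V^*).
\]
\end{prop}

\begin{proof}
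The forms $a_n$ are $K$-invariant, so truncating the $K$-type expansion of $\eta$ does not increase them. We may therefore assume $\eta\in V^\vee$. Put
\[
p_R(\eta)=\sup\{\|(\eta\circ\pi(e^X))[1]\|:X\in\p,\ |X|\le R\}.
\]
In the Hilbert space $\{v:\|e^{\delta\Lambda}v\|<\infty\}$, consider for each integer $R\ge1$ the closed absolutely convex set of $v$ with $|\eta(v)|\le R\,p_R(\eta)$ for all $\eta\in V^\vee$. These sets cover the space, by Fact \ref{fact:glob} 2) and $G=\exp(\p)K$. By Baire's theorem one of them contains a ball about $0$. Hence $\|e^{-\delta\Lambda}\eta\|\le Cp_R(\eta)$ for some $R$.

Put $C_1=C_0\dim\p$, and choose $\eps$ with $\eps e^{C_1R}<\pi/4$. It remains to prove $p_R(\eta)\le C\|\eta\|_{\pi/2-\eps}$.

For $\pi/4\le t\le\pi/2-\eps$ let $w_t(n)^2=(n+1)t^{2n-1}/n!^2$. This sequence is $(t,0)$-adapted with $A=2$, and
\[
\frac\partial{\partial t}\|\eta\|_t^2=2\|\eta\|_{w_t}^2-\frac2t\|\eta\|_t^2,\qquad
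w_t(n+1)w_t(n)=\frac{t^{2n}}{n!^2}\Bigl(1+O\bigl(\tfrac1{n+1}\bigr)\Bigr).
\]
Write $\langle\ ,\ \rangle_t$ for the inner product of $\|\cdot\|_t$. The second formula gives
\[
L_{w_t,\eta}(\Re X)=\Re\langle\eta\circ X,\eta\rangle_t+O(\|\eta\|_t^2)\qquad(X\in\p).
\]

Let $X$ belong to an orthonormal basis of $\p$. For each $t_1$ in our interval, Proposition \ref{prop:avoid} 3) gives $c<C_0(\pi/2-t_1)$ with $c\pm\Re X>0$ on $\Gamma_{t_1}$. Theorem \ref{thm:gar} applies to these two polynomials and to all $w_t$ with $t$ near $t_1$. By compactness of the interval and linearity in $X$, we obtain
\begin{equation}\label{eqn:energy}
|\Re\langle\eta\circ X,\eta\rangle_t|\le C_1\Bigl(\frac\pi2-t\Bigr)\|\eta\|_{w_t}^2+C\|\eta\|_t^2
\end{equation}
for all unit vectors $X\in\p$, uniformly in $t$. By Lemma \ref{lem:iota}, the norms are finite and \eqref{eqn:energy} is valid for every continuous functional on $\Hc$.

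Now put $\eta_s=\eta\circ\pi(e^{sX})$ and $t(s)=\pi/2-\eps e^{C_1s}$ for $0\le s\le R$. Lemma \ref{lem:iota} allows us to differentiate $E(s)=\|\eta_s\|^2_{t(s)}$ term by term. Since $t'=-C_1(\pi/2-t)$, the terms with $\|\eta_s\|_{w_t}^2$ cancel, and \eqref{eqn:energy} gives $E'\le CE$. Hence
\[
\|\eta_s[1]\|^2\le E(s)\le e^{CR}\|\eta\|^2_{\pi/2-\eps}.\qedhere
\]
\end{proof}

Propositions \ref{prop:radius} and \ref{prop:compare} show that every solution of \eqref{eqn:sys} is a hyperfunction vector:
\begin{equation}\label{eqn:hyper}
\|e^{-\delta\Lambda}\eta\|<\infty\qquad\text{for all }\delta>0 .
\end{equation}

\section{From hyperfunction vectors to distribution vectors}\label{sec:dist}

At the final time $t=\pi/2$ the moving cone may meet $\Sigma$ again. By Lemma \ref{lem:KN}, some element of $\h$ changes the length of each non-zero point of $\Sigma\cap i\g$ to first order. We exploit this by a positive commutator argument of the kind used at radial points \cite{Me}.

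In this section $Y$ runs over a basis of $\h$. We put $Q_Y=[\Lambda^2,Y]\in U_2$ and $M_Y=Q_Y\Lambda^{-2}\in\Psi^0$.

\begin{lem}\label{lem:ell}
There is a constant $C$ such that, for all $y\in V^\vee$,
\[
\|y\|^2\le C\Bigl(\sum_Y\|M_Yy\|^2+\sum_Y\|Y\Lambda^{-1}y\|^2+\sum_j\|\hat f_j\Lambda^{-k_j}y\|^2+\|\Lambda^{-1}y\|^2\Bigr).
\]
\end{lem}

\begin{proof}
Otherwise there are unit vectors $y_l$ for which the bracket tends to zero. Put $\operatorname{Op}(f)=\sum_k\hat f^{(k)}\Lambda^{-k}\in\Psi^0$. By \eqref{eqn:skew}, $\operatorname{Op}$ is a $*$-homomorphism modulo $\Psi^{-1}$ on the polynomial functions on $i\g$.

Along a subsequence, $\ell(f)=\lim\langle\operatorname{Op}(f)y_l,y_l\rangle$ is therefore a state on this commutative $*$-algebra. It satisfies $\ell(|X|^2|f|^2)\le C_X\ell(|f|^2)$ for $X\in\g$. By the spectral theorem for commuting bounded self-adjoint operators, $\ell$ is a probability measure on $i\g$.

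The symbol of $\Lambda^2$ on $i\g$ is $\kappa(\xi)=\frac12(|\xi|^2+(\xi,\xi))$. The symbol of $Q_Y$ is thus $\{\kappa,Y\}(\xi)=([\xi,\xi^*],Y)$. A point in the support of $\ell$ satisfies $\kappa(\xi)=1$, $\xi\in\Sigma$ and $[\xi,\xi^*]\perp\h$. This contradicts Lemma \ref{lem:KN}.
\end{proof}

\begin{prop}\label{prop:dist}
Every solution of \eqref{eqn:sys} satisfies $\|\Lambda^{-s}\eta\|<\infty$ for some $s$.
\end{prop}

\begin{proof}
We view $\eta$ in $V^*\otimes\C^e$, where $Y\eta=0$ and $\hat f_j\eta=(-1)^{k_j}c_j\eta$. For $s\ge1$ and $0<\delta\le1$ put
\[
\omega(\lambda)=\lambda^{-s}e^{-\delta\lambda},\quad\sigma(\lambda)=s+\delta\lambda,\quad u=\omega(\Lambda)\eta,\quad y=\sigma(\Lambda)^{1/2}u .
\]
By \eqref{eqn:hyper}, $u$ and $y$ are smooth vectors, so Lemma \ref{lem:ell} applies to $y$. Below, $C$ is independent of $s$ and $\delta$, and $C_s$ is independent of $\delta$. We write $\mathcal E$ for any quantity of the form $C\delta\|y\|+C_s\|\Lambda^{-1}y\|$.

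For bounded $|\lambda'-\lambda|$ we have $\sigma(\lambda')/\sigma(\lambda)=1+O(\lambda^{-1})$, uniformly in $s$ and $\delta$. Taylor's formula gives
\begin{gather}
\Bigl|1-\frac{\omega(\lambda')}{\omega(\lambda)}\Bigr|\le C\delta+\frac{C_s}\lambda,\label{eqn:t1}\\
\Bigl|1-\frac{\omega(\lambda')}{\omega(\lambda)}-\sigma(\lambda)\frac{\lambda'^2-\lambda^2}{2\lambda^2}\Bigr|\le\frac{\sigma(\lambda)}\lambda\Bigl(C\delta+\frac{C_s}\lambda\Bigr).\label{eqn:t2}
\end{gather}
Commute $Y$ and $\hat f_j$ past the weights, and use \eqref{eqn:t1} and the equations for $\eta$. This gives
\begin{equation}\label{eqn:e1}
\|Y\Lambda^{-1}y\|\le\mathcal E,\qquad\|\hat f_j\Lambda^{-k_j}y\|\le\mathcal E .
\end{equation}

Next, $Yu=[Y,\omega(\Lambda)]\eta$. So $Yu$ is obtained from $u$ by the blocks of $Y$, multiplied by $1-\omega(\lambda_{\gamma'})/\omega(\lambda_\gamma)$. The blocks of $Q_Y$ are those of $Y$, multiplied by $\lambda_{\gamma'}^2-\lambda_\gamma^2$. By \eqref{eqn:t2},
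\[
Yu=\bigl(\tfrac12M_Y+R_Y\bigr)\sigma(\Lambda)u,
\]
where $R_Y$ has the same band as $Y$ and blocks bounded by $C\delta+C_s/\lambda_\gamma$. Consequently
\[
\tfrac12\|M_Yy\|^2\le\Re\langle Yu,M_Yu\rangle+\mathcal E\|y\| .
\]

On the other hand, \eqref{eqn:skew} gives $M_Y^\dagger-M_Y\in\Psi^{-1}$. Also $[M_Y,Y]\in\Psi^0$, because $[Q_Y,Y]\in U_2$. Hence $M_Y^\dagger Y+Y^\dagger M_Y\in\Psi^0$, and
\[
|\Re\langle Yu,M_Yu\rangle|\le C\|u\|^2\le Cs^{-1}\|y\|^2 .
\]
Together with \eqref{eqn:e1} and Lemma \ref{lem:ell}, these estimates give
\[
\|y\|^2\le C(s^{-1}+\delta)\|y\|^2+C_s\|\Lambda^{-1}y\|\,\|y\| .
\]

Fix a large $s$. For all small $\delta$ we get $\|y\|\le C'\|\Lambda^{-1}y\|$, with $C'$ independent of $\delta$. Thus $\|y\|$ is at most $2C'$ times the norm of the part of $y$ with $\lambda_\gamma\le2C'$. This part involves finitely many $\gamma$ and stays bounded as $\delta\to0$. Since $\|u\|\le\|y\|$, monotone convergence gives $\|\Lambda^{-s}\eta\|<\infty$.
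\end{proof}

\section{Automatic continuity for $G\downarrow H$}

We return to an arbitrary reductive pair, and first state the result for functionals.

\begin{thm}\label{thm:func}
Let $\eta\in V^*$ vanish on $\h V$. If $\eta\circ U(\g_\C)^H$ is finite dimensional, then $\eta$ extends continuously to $V^\infty$.
\end{thm}

\begin{proof}
A basis of $\eta\circ U(\g_\C)^H$ defines a solution $V\to\C^e$ of \eqref{eqn:sys}. If $G$ is the group of real points of $G_\C$, we conclude by Proposition \ref{prop:dist} and Fact \ref{fact:glob} 1).

In general, restrict $V$ to the identity component of $G$, which does not change $V^\infty$. Then induce to the real points of $G_\C$. The resulting module contains $V$ as a direct summand over $\g$. Extending the solution by zero preserves \eqref{eqn:sys}. Sections \ref{sec:gar}--\ref{sec:dist} use $H$ only through $\h$ and the $f_j$, so they apply to this extension.
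\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
1) Consider the reductive pair $G\times H\supset\operatorname{diag}H$, and the functional $\eta(v\otimes w)=w(Tv)$ on $V\boxtimes W^\vee$. It is invariant under $\operatorname{diag}\h$. We have the $H$-stable decomposition
\[
U(\g_\C\oplus\h_\C)=U(\g_\C)\oplus(\operatorname{diag}\h)\,U(\g_\C\oplus\h_\C).
\]
So the invariants of the left-hand side act on $\eta$ through $U(\g_\C)^H$. By Theorem \ref{thm:func}, $\eta$ is continuous.

Let $\Lambda_H$ be the analogue of $\Lambda$ for $H$. Continuity gives $\|\Lambda_H^{-s}Tv\|\le C\|\Lambda^sv\|$ for some $s$. Since $T$ commutes with $\Lambda_H^2\in U(\h_\C)$, we deduce
\[
\|\Lambda_H^{2j-s}Tv\|\le C_j\|\Lambda^{s+2j}v\|\qquad(j=0,1,2,\dots).
\]
Thus $T$ extends continuously to $V^\infty\to W^\infty$. The extension commutes with $\h$ and $K_H$, and hence with $H$.

2) The algebra $U(\g_\C)^H$ preserves $\Hom_{\h,K_H}(V,W)$. So the `if' part follows from 1).

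Conversely, $\Hom_{\h,K_H}(V,W)$ is the full dual of the space of coinvariants $(V\otimes W^\vee)_{\h,K_H}$, whose dimension is at most countable. If it is infinite, the dual is the Fr\'echet space $\C^{\mathbb N}$ for pointwise convergence. The functionals bounded by a fixed continuous seminorm form a compact, hence nowhere dense, subset. Countably many such subsets cover the image of \eqref{eqn:res}. By Baire's theorem, \eqref{eqn:res} is not onto.
\end{proof}

Theorem \ref{thm:func} may be compared with earlier results. For symmetric pairs it is the theorem of van den Ban--Delorme \cite{BaD} and Brylinski--Delorme \cite{BrD}. For spherical reductive $H_\C$, its hypothesis always holds by the finiteness theorems of Kitagawa and Li (see \cite{Li}). Frahm and \O rsted \cite{FO} studied \eqref{eqn:res} for rank one orthogonal and unitary groups by explicit computation with $K$-types. For nilradicals of parabolic subgroups, which lie outside our setting, Xiao and Yu \cite{XY} have proved Casselman's comparison conjecture in all homological degrees.

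The action of $U(\g_\C)^H$ on multiplicity spaces has been studied systematically by Kitagawa \cite{Ki1}, who also used the null cone of $H$ in $\h^\perp$ to characterize discrete decomposability \cite{Ki2}. A deformation between the two nilpotent cones, based on Kronheimer's work, is central to the Schmid--Vilonen theorem on wave front cycles \cite{SV}. Theorem \ref{thm:gar} realizes such a deformation by norms on a given module. This is what allows us to work with one functional at a time.

\section{Small representations and symmetric pairs}

In this section $[\g_\C,\g_\C]$ is simple, and $\mathcal O_{\min}$ is its minimal nilpotent orbit. We call $V$ \emph{small} if $\AV(V)\subset\overline{\mathcal O_{\min}}$. Equivalently, its Gelfand--Kirillov dimension is at most $\frac12\dim\mathcal O_{\min}$. Minimal representations are small. So are the representations $\pi_{\mu,\delta}$ of $GL(N,\R)$ in \cite{KOP}, for all complex $\mu$.

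\begin{thm}\label{thm:small}
\begin{enumerate}
\item[1)] If $V$ is small and $(G,H)$ is a symmetric pair, then \eqref{eqn:res} is bijective for every Harish-Chandra module $W$ of $H$.
\item[2)] If $V_1$ and $V_2$ are small, then every $(\g,K)$-homomorphism from $V_1\otimes V_2$ to a Harish-Chandra module $W$ extends continuously to $V_1^\infty\widehat\otimes V_2^\infty\to W^\infty$.
\end{enumerate}
\end{thm}

The multiplicities in these two settings are known to be bounded (see \cite{Ko2}). We need only their finiteness in the algebraic category, and give a direct proof.

\begin{lem}\label{lem:pair}
Let $\xi_1,\xi_2\in\overline{\mathcal O_{\min}}$. If $(\xi_1,\xi_2)=0$ and $[\xi_1,\xi_1^*]+[\xi_2,\xi_2^*]=0$, then $\xi_1=\xi_2=0$.
\end{lem}

\begin{proof}
For a highest root vector $\xi$, the map $(\ad\xi)^2$ is a multiple of $X\mapsto(\xi,X)\xi$. So $[\xi_1,\xi_2]$ commutes with $\xi_1$ and $\xi_2$. The two elements therefore lie in a Borel subalgebra, and, being nilpotent, in its nilradical. Hence the closure of the $G_\C$-orbit of the pair contains $0$. By convexity, as in Lemma \ref{lem:KN}, the second hypothesis says that the pair has minimal norm in this orbit.
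\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:small}]
1) Let $\sigma$ be the involution defining $\h$. On $[\g,\g]$ it commutes with $\theta$, because $\h$ is $\theta$-stable. Put
\[
\mathcal S=\{\xi\in\AV(V):-\tfrac12(\xi+\sigma\xi)\in\AV(W^\vee)\}.
\]
For $\xi\in\mathcal S$ the element $\xi+\sigma\xi$ is nilpotent, so $(\xi,\sigma\xi)=0$. Suppose that $\xi$ has minimal norm in the closure of a $K_{H,\C}$-orbit in $\mathcal S$. Then $[\xi,\xi^*]\in i\kk$ is orthogonal to $\h$, that is, $[\xi,\xi^*]+[\sigma\xi,(\sigma\xi)^*]=0$. Lemma \ref{lem:pair} gives $\xi=0$. Thus every $K_{H,\C}$-orbit in $\mathcal S$ has $0$ in its closure.

Take a $K\times K_H$-stable good filtration of $V\otimes W^\vee$. Let $\mathcal M$ be the quotient of its graded module by the action of $\operatorname{diag}\h$. The support of $\mathcal M$ is isomorphic to $\mathcal S$. So homogeneous $K_H$-invariant polynomials of positive degree act nilpotently on $\mathcal M$. The space $\mathcal M^{K_H}$ is finitely generated over the finitely generated ring of invariants, and is therefore finite dimensional. It maps onto the graded space of $(V\otimes W^\vee)_{\h,K_H}$. Now apply Theorem \ref{thm:main} 2).

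2) Use the same argument for $G\times G\supset\operatorname{diag}G$. The set $\mathcal S$ now consists of pairs in $\AV(V_1)\times\AV(V_2)$ with nilpotent sum, and Lemma \ref{lem:pair} applies directly.
\end{proof}

\section{Algebraic and smooth theta lifts}

Let $H_1$ and $H_2$ be commuting reductive subgroups of $G$, and put $K_j=H_j\cap K$. For Harish-Chandra modules $V$ of $G$ and $W$ of $H_1$, the algebraic big theta lift is the $(\h_2,K_2)$-module
\[
\Theta(W):=(V\otimes W^\vee)_{\h_1,K_1}.
\]
The smooth big theta lift $\Theta^\infty(W)$ is the largest Hausdorff quotient of $(V\boxtimes W^\vee)^\infty$ on which $H_1$, acting diagonally, is trivial.

\begin{thm}\label{thm:theta}
If $\Theta(W)$ has finite length, then $\Theta^\infty(W)\simeq\Theta(W)^\infty$ as representations of $H_2$.
\end{thm}

\begin{proof}
Embed $H_1\times H_2$ into $G\times H_1$ by $(h_1,h_2)\mapsto(h_1h_2,h_1)$. Regard $\Theta(W)$ as a Harish-Chandra module of this subgroup, with trivial action of $H_1$. The homomorphisms $V\boxtimes W^\vee\to\Theta(W)$ form the finite dimensional space $\operatorname{End}_{\h_2,K_2}\Theta(W)$. By Theorem \ref{thm:main}, the quotient map extends continuously. So the natural map $\Theta(W)\to\Theta^\infty(W)$ is injective.

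Its image is dense and admissible, and is therefore the space of all $K_2$-finite vectors. Since $\Theta^\infty(W)$ is a smooth Fr\'echet representation of moderate growth, the Casselman--Wallach theorem applies.
\end{proof}

For classical dual pairs which are not quaternionic of type I, Bao and Sun \cite{BS} proved that the algebraic and smooth correspondences of irreducible representations agree. Loke and Savin \cite{LS} have shown that $\Theta(W)$ has finite length for thirteen dual pairs in the split groups of types $E_6$, $E_7$ and $E_8$, where $V$ is the minimal representation and $W$ is irreducible. Theorem \ref{thm:theta} identifies the smooth lifts for these pairs. It also transfers algebraic results on irreducible quotients of finite length lifts, such as those of Savin \cite{Sa}, to smooth representations.

\section{Formal eigenfunctions on $G/H$}

We close with a geometric form of Theorem \ref{thm:func}. Let $G\supset H$ be a reductive pair of connected groups. The algebra $U(\g_\C)$ and the algebra $\mathbb D(G/H)$ of invariant differential operators act on formal power series at the origin $o\in G/H$. These two actions commute.

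\begin{thm}\label{thm:formal}
Let $f$ be a formal power series at $o$. Assume that $\mathbb D(G/H)f$ is finite dimensional, and that $U(\kk_\C)f$ is a finite dimensional module which integrates to $K$. Then $f$ is the Taylor series of a real analytic function $F$ on the whole of $G/H$, and
\[
|F(gH)|\le C\bigl(|g|+|g^{-1}|\bigr)^q
\]
for some constants $C$ and $q$.
\end{thm}

\begin{proof}
The center of $U(\g_\C)$ acts through $\mathbb D(G/H)$. So $V=U(\g_\C)f$ is a Harish-Chandra module. Evaluation at $o$ is a functional $\eta$ on $V$ which vanishes on $\h V$.

For $a\in U(\g_\C)^H$ there is $D_a\in\mathbb D(G/H)$ with $(a\phi)(o)=(D_a\phi)(o)$ for all formal series $\phi$. Then $\eta(auf)=(uD_af)(o)$ for $u\in U(\g_\C)$. Thus $\eta\circ a$ depends linearly on $D_af$ alone, and $\eta\circ U(\g_\C)^H$ is finite dimensional.

By Theorem \ref{thm:func}, $\eta$ extends to an $H$-invariant continuous functional on $V^\infty$. The function $F(gH)=\eta(\pi(g^{-1})f)$ has Taylor series $f$. It is real analytic, being finite under $K$ and under the center of $U(\g_\C)$. The bound follows from the moderate growth of $V^\infty$.
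\end{proof}

\begin{thebibliography}{GKKS}
\footnotesize
\bibitem[AGKL]{AGKL} A. Aizenbud, D. Gourevitch, B. Kr\"otz, G. Liu, Hausdorffness for Lie algebra homology of Schwartz spaces and applications to the comparison conjecture, Math. Z. 283 (2016); arXiv:1403.5917.
\bibitem[BaD]{BaD} E. van den Ban, P. Delorme, Quelques propri\'et\'es des repr\'esentations sph\'eriques pour les espaces sym\'etriques r\'eductifs, J. Funct. Anal. 80 (1988).
\bibitem[BS]{BS} Y. Bao, B. Sun, Coincidence of algebraic and smooth theta correspondences, Represent. Theory 21 (2017).
\bibitem[BK]{BK} J. Bernstein, B. Kr\"otz, Smooth Fr\'echet globalizations of Harish-Chandra modules, Israel J. Math. 199 (2014).
\bibitem[BrD]{BrD} J.-L. Brylinski, P. Delorme, Vecteurs distributions $H$-invariants pour les s\'eries principales g\'en\'eralis\'ees d'espaces sym\'etriques r\'eductifs et prolongement m\'eromorphe d'int\'egrales d'Eisenstein, Invent. Math. 109 (1992).
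\bibitem[Bry]{Bry} R. Brylinski, Instantons and K\"ahler geometry of nilpotent orbits, arXiv:math/9811032.
\bibitem[Do]{Do} S. K. Donaldson, Nahm's equations and the classification of monopoles, Comm. Math. Phys. 96 (1984).
\bibitem[F\O]{FO} J. Frahm, B. \O rsted, The compact picture of symmetry breaking operators for rank one orthogonal and unitary groups, arXiv:1404.1171.
\bibitem[GKKS]{GKKS} H. Gimperlein, B. Kr\"otz, J. J. Kuit, H. Schlichtkrull, A Paley--Wiener theorem for Harish-Chandra modules, Camb. J. Math. 10 (2022); arXiv:2010.04464.
\bibitem[Go]{Go} R. Goodman, Analytic and entire vectors for representations of Lie groups, Trans. Amer. Math. Soc. 143 (1969).
\bibitem[H\"o]{Ho} L. H\"ormander, \emph{An Introduction to Complex Analysis in Several Variables}, 3rd ed., North-Holland, 1990.
\bibitem[HM]{HM} R. L. Hudson, G. R. Moody, Locally normal symmetric states and an analogue of de Finetti's theorem, Z. Wahrsch. Verw. Gebiete 33 (1976).
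\bibitem[KN]{KN} G. Kempf, L. Ness, The length of vectors in representation spaces, Lecture Notes in Math. 732, Springer, 1979.
\bibitem[Ki1]{Ki1} M. Kitagawa, Construction of irreducible $U(\g)^{G'}$-modules and discretely decomposable restrictions, SIGMA 21 (2025), 095; arXiv:2410.17125.
\bibitem[Ki2]{Ki2} M. Kitagawa, Criteria for discrete decomposability and admissibility in the branching problem, arXiv:2609.06458.
\bibitem[Ko1]{Ko1} T. Kobayashi, Shintani functions, real spherical manifolds, and symmetry breaking operators, arXiv:1401.0117.
\bibitem[Ko2]{Ko2} T. Kobayashi, Multiplicity in restricting minimal representations, Springer Proc. Math. Stat. 396, 2022.
\bibitem[K\O P]{KOP} T. Kobayashi, B. \O rsted, M. Pevzner, Geometric analysis on small unitary representations of $GL(N,\R)$, J. Funct. Anal. 260 (2011).
\bibitem[KO]{KO} T. Kobayashi, T. Oshima, Finite multiplicity theorems for induction and restriction, Adv. Math. 248 (2013).
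\bibitem[Kr]{Kr} P. B. Kronheimer, Instantons and the geometry of the nilpotent variety, J. Differential Geom. 32 (1990).
\bibitem[Li]{Li} W.-W. Li, Higher localization and higher branching laws, arXiv:2207.08994.
\bibitem[LS]{LS} H. Y. Loke, G. Savin, A finiteness result for split exceptional dual pairs, arXiv:2610.38222.
\bibitem[Me]{Me} R. B. Melrose, Spectral and scattering theory for the Laplacian on asymptotically Euclidian spaces, in \emph{Spectral and Scattering Theory}, Dekker, 1994.
\bibitem[Ne]{Ne} E. Nelson, Analytic vectors, Ann. of Math. 70 (1959).
\bibitem[PrS]{PrS} A. Pressley, G. Segal, \emph{Loop Groups}, Oxford University Press, 1986.
\bibitem[PuS]{PuS} M. Putinar, C. Scheiderer, Quillen property of real algebraic varieties, M\"unster J. Math. 7 (2014).
\bibitem[Sa]{Sa} G. Savin, The split exceptional theta correspondence for $\mathrm{PGL}_2\times F_4$, arXiv:2611.36739.
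\bibitem[Sc]{Sc} W. Schmid, Boundary value problems for group invariant differential equations, Ast\'erisque, hors s\'erie (1985).
\bibitem[SV]{SV} W. Schmid, K. Vilonen, Characteristic cycles and wave front cycles of representations of reductive Lie groups, Ann. of Math. 151 (2000).
\bibitem[Ve]{Ve} M. Vergne, Instantons et correspondance de Kostant--Sekiguchi, C. R. Acad. Sci. Paris S\'er. I 320 (1995).
\bibitem[Wa]{Wa} N. R. Wallach, \emph{Real Reductive Groups I}, Academic Press, 1988.
\bibitem[XY]{XY} J. Xiao, J. Yu, A proof of Casselman's comparison conjecture, arXiv:2611.25367.
\end{thebibliography}
\end{document}
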